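\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathbb G}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title{Stickelberger elements and the Coates-Sinnott conjecture at the prime 2}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{19F27, 11R70, 11R23, 11R42}
\keywords{K-theory, \'etale cohomology, number field, Stickelberger element,
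Coates-Sinnott conjecture, Brumer-Stark conjecture}

\begin{abstract}
In this paper we prove the Coates-Sinnott conjecture, including its $2$-primary part, for every
abelian extension $F$ of a totally real number field such that $F$ is a CM field or is totally real.
Thus the higher Stickelberger ideals annihilate the even K-groups of the ring of integers of $F.$
We show that this conjecture is a consequence of the Brumer-Stark conjecture for the layers of the
cyclotomic towers over $F,$ which is a theorem of Dasgupta, Kakde, Silliman and Wang. The deduction
uses no main conjecture of Iwasawa theory and no hypothesis on $\mu$-invariants. For the remaining
abelian extensions we obtain the conjecture up to an explicit power of $2.$ As an application we
construct integral, Galois equivariant Stickelberger splitting maps for the Quillen localization sequence.
\end{abstract}

\maketitle

\section{Introduction}

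Let $k$ be a totally real number field and let $F/k$ be a finite abelian extension with Galois
group $G.$ Let $S$ be a finite set of places of $k$ which contains the archimedean places and the
places ramified in $F.$ For $n \geq 1$ the values of the partial zeta functions define the higher
Stickelberger element
$$\Theta_{S}(F,-n) := \sum_{\sigma \in G} \zeta_{S}(\sigma,-n)\, \sigma^{-1} \, \in \, \Q[G].$$
Put $W^{n+1}(F) := H^0(F, \Q/\Z(n+1)).$ By a theorem of Deligne and Ribet \cite{DR},
$$\mathcal{I}_{S}(F,n) := \Ann_{\Z[G]}(W^{n+1}(F)) \cdot \Theta_{S}(F,-n)$$
is an ideal of $\Z[G].$ The Coates-Sinnott conjecture asserts that this ideal annihilates
$K_{2n}(\cO_F).$ Our purpose is to prove the conjecture, with no prime excluded, whenever $F$ is a CM
field or a totally real field.
\medskip

Coates and Sinnott \cite{CS} proposed the conjecture for $k = \Q,$ in a slightly weaker form, as an
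analogue of Stickelberger's theorem, and they treated the group $K_2$ away from its $2$-primary part.
Banaszak \cite{Ba} used Gauss sums to split the boundary map of the localization sequence up to a
Stickelberger element, and obtained annihilators of the divisible elements of $K_{2n}(F).$ Banaszak
and Popescu \cite{BP} extended this construction to totally real base fields, with Brumer-Stark
elements in place of Gauss sums. For the whole group $K_{2n}(\cO_F)$ and an odd prime $l,$ the
$l$-primary part of the conjecture was approached through equivariant Iwasawa theory by Burns and
Greither \cite{BG} and by Nguyen Quang Do \cite{Ng}. Greither and Popescu \cite{GP} proved it under
the assumption $\mu = 0.$ Johnston and Nickel \cite{JN} removed this assumption, by deriving the
equivariant main conjecture from the results of Dasgupta and Kakde \cite{DK} on Fitting ideals of
class groups.
\medskip

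These results leave out the prime $2.$ The closest earlier result there is due to Taleb \cite{Tal}.
It assumes both the $2$-adic main conjecture and the vanishing of the $2$-adic $\mu$-invariant, and
the latter is an open problem for general $k.$ What is new in Theorems \ref{Theorem 1.2} and
\ref{Theorem 1.3} below is the $2$-primary part without these assumptions. For odd primes we obtain a
different proof of the annihilation statement of \cite{JN}. We make no assertion about Fitting ideals.
\medskip

Our starting point is the Brumer-Stark conjecture. It was proved away from $2$ in \cite{DK} and
integrally by Dasgupta, Kakde, Silliman and Wang \cite{DKSW}. We use only its classical statement
(Theorem \ref{BS}), and none of the finer results of these papers. As in \cite{CS} and \cite{Co}, we
go up the cyclotomic tower, twist, and descend. The difficulty is that the Brumer-Stark conjecture
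concerns class groups, while the module which descends to $K_{2n}$ is an extension of a module of
local invariants by a limit of class groups. The Stickelberger element kills the two ends of this
extension, and one has to show that it kills the middle term. We prove that its image in a suitable
quotient is torsion and is fixed by the Galois group of the tower, and that this quotient has no such
element other than $0.$ At the prime $2$ the argument must be carried out with one half of the
Stickelberger element. This is possible because Brumer-Stark elements have absolute value $1$ at the
archimedean places.
\bigskip

We now describe the contents of the paper. Chapter 2 fixes the notation and states the results that
we quote. In chapter 3 we study \'etale cohomology in the tower $F(\mu_{l^\infty}),$ modified at an
auxiliary prime $\fq.$ The inverse limit of the second cohomology groups of $\Z_l(1)$ is denoted by
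$Y.$ The limit $\Theta$ of the modified Stickelberger elements at $s = 0$ can be written as
$\Theta = (1-c)\,\theta,$ where $c$ is the complex conjugation. In chapter 4 we prove:

\begin{theorem}\label{Theorem 1.1}
Let $F$ be a CM field or a totally real field. For every prime $l \geq 2:$
$$\theta\, Y \, \subset \, (1+c)\, Y.$$
In particular $\Theta \, Y = 0.$
\end{theorem}

\noindent
In chapter 5 we descend to $F$ and obtain the cohomological form of the conjecture:

\begin{theorem}\label{Theorem 1.2}
Let $F$ be a CM field or a totally real field. For every $n \geq 1$ and every prime $l \geq 2:$
$$\mathcal{I}_{S}(F,n) \cdot H^2(\cO_{F,S}[1/l], \, \Z_l(n+1)) = 0.$$
\end{theorem}

\noindent
The comparison of K-theory with \'etale cohomology then gives our main result:

\begin{theorem}\label{Theorem 1.3}
Let $F$ be a CM field or a totally real field. For every $n \geq 1:$
$$\mathcal{I}_{S}(F,n) \cdot K_{2n}(\cO_{F,S}) = 0.$$
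In particular $\mathcal{I}_{S}(F,n)$ annihilates $K_{2n}(\cO_F),$ so the Coates-Sinnott conjecture
holds for $F/k.$
\end{theorem}

\noindent
If $F$ is neither a CM field nor totally real, our result falls short of the conjecture by a power of $2:$

\begin{theorem}\label{Theorem 1.4}
Let $F/k$ be any finite abelian extension. Let $F_0$ be the largest intermediate field which is a CM
field or is totally real. Then $[F:F_0]$ divides $2^{[k:\Q]-1},$ and for every $n \geq 1:$
$$[F:F_0] \cdot \mathcal{I}_{S}(F,n) \cdot K_{2n}(\cO_{F,S}) = 0.$$
\end{theorem}

\noindent
In chapter 6 we consider the boundary map
$\partial : K_{2n}(F) \rightarrow \bigoplus_v K_{2n-1}(\kappa_v)$ and obtain an integral version of
the splitting maps of \cite{Ba} and \cite{BP}:

\begin{corollary}\label{Corollary 1.5}
Let $F$ be a CM field or a totally real field, let $n \geq 1$ and let $\xi \in \mathcal{I}_S(F,n).$
There is a unique homomorphism
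$$\lambda_{\xi} \, : \, \bigoplus_v K_{2n-1}(\kappa_v) \rightarrow K_{2n}(F)$$
such that $\lambda_\xi \circ \partial = \xi.$ It is $G$-equivariant and
$\partial \circ \lambda_\xi = \xi.$
\end{corollary}

\section{Notation and quoted results}

\subsection{Notation}
\begin{enumerate}
\item $l$ is a prime number. The case $l = 2$ is allowed throughout.
\item $L$ denotes a finite abelian extension of $k.$
\item $G(L/k)$ is the Galois group, and $\sigma_v \in G(L/k)$ is the arithmetic Frobenius of an
unramified prime $v$ of $k.$
\item $\kappa_v$ is the residue field of a finite prime $v,$ and $Nv := |\kappa_v|.$
\item $\Sigma := S \cup \{v : \, v \,|\, l\}.$
\item $\Sigma_f(L)$ is the set of finite primes of $L$ over $\Sigma.$
\item $\cO_{L,\Sigma}$ is the ring of elements of $L$ which are integral outside $\Sigma_f(L).$
The ring $\cO_{L,S}$ is defined in the same way.
\item $\fq$ is a prime of $k$ outside $\Sigma.$ For $\alpha \in L^\times$ we write $\alpha \equiv 1$
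if $\alpha$ is a unit with residue $1$ at every prime of $L$ over $\fq.$
\item $U(L) := \{u \in \cO_{L,\Sigma}^\times : \, u \equiv 1\}.$
\item $Cl^{\fq}(L)$ is the group of fractional ideals of $L$ prime to $\fq,$ modulo the ideals
$(\alpha)$ with $\alpha \equiv 1.$ It is finite.
\item $Cl^{\fq}_{\Sigma}(L)$ is the quotient of $Cl^{\fq}(L)$ by the classes of the primes in
$\Sigma_f(L).$
\item If $L$ is a CM field, then $c$ is its complex conjugation and $L^+$ is the field fixed by $c.$
\end{enumerate}

\subsection{Stickelberger elements}
Let $L/k$ be unramified outside $\Sigma.$ For $\mathrm{Re}\, s > 1$ put
$$\Theta_{\Sigma}(L,s) := \prod_{v \notin \Sigma} (1 - Nv^{-s}\sigma_v^{-1})^{-1}, \qquad
\Theta_{\Sigma}^{\fq}(L,s) := (1 - N\fq^{1-s}\sigma_{\fq}^{-1})\, \Theta_{\Sigma}(L,s).$$
These functions continue holomorphically to $s \not= 1.$ They are compatible with the projections of
group rings as $L$ varies. We use the same notation with $S$ in place of $\Sigma$ when $L \subset F.$

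Let $\chi$ be a complex character of $G(L/k).$ Then $\chi(\Theta_\Sigma(L,s))$ is the product of the
primitive L-function $L(s,\chi^{-1})$ and of the factors $1 - Nv^{-s}\chi^{-1}(\sigma_v),$ where $v$
runs over the finite primes in $\Sigma$ at which $\chi$ is unramified. Hence:
\begin{equation}
\chi(\Theta_{\Sigma}(L,0)) = 0 \quad \text{if $\chi$ is trivial on the decomposition group of a finite
$v \in \Sigma.$}
\label{finite zero}
\end{equation}
Let $c_v \in G(L/k)$ be the complex conjugation at a real place $v$ of $k.$ By the functional
equation, $L(-n,\chi^{-1}) = 0$ whenever
\begin{equation}
n \geq 0, \qquad (n,\chi) \not= (0,1), \qquad \chi(c_v) = (-1)^n \,\, \text{for some real place } v.
\label{infinite zero}
\end{equation}
Since $\Sigma$ contains a finite prime, it follows that for a CM field $L:$
\begin{equation}
(1+c)\, \Theta_{\Sigma}^{\fq}(L,0) = 0.
\label{minus}
\end{equation}

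Assume that $\mu_{l^r} \subset L,$ and let $\omega : G(L/k) \rightarrow (\Z/l^r)^\times$ be the
cyclotomic character. Let $t_n$ be the automorphism of the ring $\Z/l^r[G(L/k)]$ given by
$$t_n(\sigma) := \omega(\sigma)^{-n}\sigma.$$
The following theorem holds for all primes $l,$ including $l = 2.$

\begin{theorem}[Deligne-Ribet \cite{DR}]\label{DR}
For every $n \geq 0$ the element $\Theta_{\Sigma}^{\fq}(L,-n)$ has rational, $l$-integral
coefficients. If $\mu_{l^r} \subset L$ then
$$\Theta_{\Sigma}^{\fq}(L,-n) = t_n(\Theta_{\Sigma}^{\fq}(L,0)) \quad \text{in} \quad \Z/l^r[G(L/k)].$$
\end{theorem}

The next lemma is well known (cf. \cite{Co}). We recall its short proof.

\begin{lemma}\label{generators}
Let $j \geq 1.$ Let $\mathcal{Q}$ be a set consisting of all but finitely many primes of $k,$ none of
which ramifies in $F$ or divides $|W^j(F)|.$ Then the ideal $\Ann_{\Z[G]}(W^j(F))$ is generated by
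the elements $1 - N\fq^{j}\sigma_{\fq}^{-1}$ with $\fq \in \mathcal{Q}.$
\end{lemma}
\begin{proof}
The group $W^j(F)$ is cyclic, say of order $w,$ and $\sigma_\fq$ acts on it by $N\fq^j.$ So the ideal
$I$ generated by these elements is contained in the annihilator, which has index $w$ in $\Z[G].$ By
Chebotarev's theorem every element of $G$ is congruent modulo $I$ to at least two different integers.
Hence $\Z[G]/I = \Z/w'$ for some $w' \geq 1.$ We have $N\fq^j \equiv 1 \bmod w'$ for all
$\fq \in \mathcal{Q}$ which split completely in $F.$ By Chebotarev's theorem for $F(\mu_{w'})/k,$ the
absolute Galois group of $F$ acts trivially on $\mu_{w'}^{\otimes j}.$ Hence $w' \,|\, w,$ and the two
ideals are equal.
\end{proof}

\subsection{The Brumer-Stark theorem}
The following statement is the Brumer-Stark conjecture of Tate \cite{Ta}, in its form with an
auxiliary prime.

\begin{theorem}[Dasgupta-Kakde \cite{DK}, Dasgupta-Kakde-Silliman-Wang \cite{DKSW}]\label{BS}
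Let $L$ be a CM field, abelian over $k$ and unramified outside $\Sigma.$ Assume that $1$ is the only
root of unity $\zeta \in L$ with $\zeta \equiv 1,$ so that $\Theta_{\Sigma}^{\fq}(L,0) \in \Z[G(L/k)]$
by \cite{DR}. Let $\fP$ be a prime of $L$ over a prime of $k$ which is outside $\Sigma \cup \{\fq\}$
and splits completely in $L.$ Then there is $u \in L^\times$ such that
$$\fP^{\Theta_{\Sigma}^{\fq}(L,0)} = (u), \qquad u \equiv 1, \qquad u^{1+c} = 1.$$
\end{theorem}

\noindent
By Chebotarev's theorem every class in $Cl^{\fq}(L)$ contains such a prime $\fP.$

\subsection{K-theory and \'etale cohomology}
For $n \geq 1$ the groups $K_{2n}(\cO_{F,\Sigma})$ are finite, by results of Quillen and Borel. The
positive even K-groups of finite fields vanish, so the localization sequence gives inclusions
\begin{equation}
K_{2n}(\cO_F) \subset K_{2n}(\cO_{F,S}) \subset K_{2n}(\cO_{F,\Sigma}) \subset K_{2n}(F).
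\label{inclusions}
\end{equation}
The next theorem is a consequence of the norm residue theorem \cite{V1}, \cite{V2}. For $l = 2$ it is
due to Rognes and Weibel \cite{RW}. See also \cite[Chap. VI, Theorems 8.2 and 9.11]{We}.

\begin{theorem}\label{QL}
Let $n \geq 1.$ Assume that $l$ is odd, or that $F$ is totally imaginary, or that $n$ is odd. Then
there is a natural, hence $G$-equivariant, monomorphism
$$K_{2n}(\cO_{F,\Sigma}) \otimes \Z_l \, \longrightarrow \, H^2(\cO_{F,\Sigma}, \, \Z_l(n+1)).$$
\end{theorem}

\noindent
This map is an isomorphism unless $l = 2,$ $F$ has a real place and $n \equiv 3 \bmod 4.$ We need only
its injectivity.

\section{\'Etale cohomology in the cyclotomic tower}

\subsection{Cohomology modified at an auxiliary prime}
Let $L/k$ be unramified outside $\Sigma.$ By a module over $L$ we mean a pro-$l$ abelian group with a
continuous action of the absolute Galois group of $L,$ unramified outside $\Sigma.$ A finite module
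$M$ is a locally constant \'etale sheaf on $\spec \cO_{L,\Sigma}.$ Let $i$ be the inclusion of the
closed set of primes over $\fq$ into $\spec \cO_{L,\Sigma},$ and let $j$ be the inclusion of its
complement. Put
$$H^a_{\fq}(L,M) := H^a_{et}(\spec \cO_{L,\Sigma}, \, j_! j^* M).$$
There is the long exact sequence
\begin{equation}
\dots \rightarrow H^a_{\fq}(L,M) \rightarrow H^a(\cO_{L,\Sigma}, M) \rightarrow
\bigoplus_{w | \fq} H^a(\kappa_w, M) \rightarrow H^{a+1}_{\fq}(L,M) \rightarrow \dots
\label{relative}
\end{equation}
and all its terms are finite. For an arbitrary module we define these groups as the inverse limits over
the finite quotients of $M.$ They are compact. Inverse limits of compact groups are exact, so a short
exact sequence of modules gives a long exact cohomology sequence.

A section of a locally constant sheaf on a connected scheme which vanishes at one point is zero.
Finite fields have cohomological dimension $1.$ Hence (\ref{relative}) and Tate's computation of the
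third cohomology \cite[Chap. I, Theorem 4.10 and Chap. II, Prop. 2.9]{Mi} give:
\begin{equation}
H^0_{\fq}(L,M) = 0, \qquad
H^3_{\fq}(L,M) \cong H^3(\cO_{L,\Sigma},M) \cong \bigoplus_{w \,\, \text{real}} H^3(L_w, M).
\label{H0H3}
\end{equation}
Moreover the map $H^2_{\fq}(L,M) \rightarrow H^2(\cO_{L,\Sigma},M)$ is surjective.

\begin{lemma}\label{right exact}
Assume that $L$ is totally imaginary or that $l$ is odd. Then the functors $H^2_{\fq}(L,-)$ and
$H^2(\cO_{L,\Sigma},-)$ are right exact. For both of them the corestriction to $L,$ from any finite
extension unramified outside $\Sigma,$ is surjective.
\end{lemma}
\begin{proof}
The third cohomology vanishes by (\ref{H0H3}), which gives the right exactness. By Shapiro's lemma
the corestriction is induced by a surjection of an induced module onto $M.$
\end{proof}

\begin{lemma}\label{Kummer}
There is an isomorphism $H^1_{\fq}(L,\Z_l(1)) \cong U(L) \otimes \Z_l$ and an exact sequence
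\begin{equation}
0 \rightarrow Cl^{\fq}_{\Sigma}(L) \otimes \Z_l \rightarrow H^2_{\fq}(L,\Z_l(1)) \rightarrow
\bigoplus_{w \in \Sigma_f(L)} \Z_l .
\label{Kummer sequence}
\end{equation}
They are equivariant for $G(L/k),$ which acts on the last term by permuting the primes. On units and
ideal classes the restriction is the natural map and the corestriction is the norm. On the last term
the corestriction adds up the coordinates over each prime.
\end{lemma}
\begin{proof}
Let $\G_{\fq}$ be the kernel of the surjection $\G_m \rightarrow i_*\G_m$ of \'etale sheaves on
$\spec \cO_{L,\Sigma}.$ Then $H^0(\G_\fq) = U(L).$ The group $H^1(\G_\fq)$ classifies line bundles
with a trivialization over $\fq,$ so it is $Cl^{\fq}_{\Sigma}(L).$ Finite fields have trivial Picard
and Brauer groups, so $H^2(\G_\fq) = Br(\cO_{L,\Sigma}).$ Since $l$ is invertible in
$\cO_{L,\Sigma},$ there is the exact sequence
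$$0 \rightarrow j_! j^* \mu_{l^r} \rightarrow \G_{\fq} \stackrel{l^r}{\longrightarrow} \G_{\fq}
\rightarrow 0.$$
We take its cohomology and pass to the limit over $r.$ The Tate module of the finite group
$Cl^{\fq}_{\Sigma}(L)$ is zero. The local invariants embed the Tate module of $Br(\cO_{L,\Sigma})$
into $\bigoplus_{w \in \Sigma_f(L)} \Z_l.$ The remaining assertions are the usual functorial properties
of the Kummer sequence and of the local invariants.
\end{proof}

\subsection{The cyclotomic tower}\label{tower}
From now on, up to the end of section \ref{descent}, $F$ is a CM field or a totally real field.

Put $E_\infty := F(\mu_{l^\infty}).$ This field is abelian over $k$ and unramified outside $\Sigma.$
Every finite prime of $k$ has only finitely many primes over it in $E_\infty.$ Hence we can choose
$E := F(\mu_{l^a}),$ with $a \geq 2$ so large that no prime of $\Sigma_f(E)$ decomposes in
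$E_\infty/E.$ Put
$$\mathcal{G} := G(E_\infty/k), \qquad \Gamma := G(E_\infty/E) \cong \Z_l,$$
and fix a topological generator $\gamma$ of $\Gamma.$ Let $E_m$ be the layer of degree $l^m$ over $E$
and let $G_m := G(E_m/k).$ Each $E_m$ is a CM field, and
$G(E_\infty/E^+) = \Gamma \times \langle c \rangle.$ We identify $\Gamma$ with $G(E_\infty^+/E^+).$

We call a prime $\fq \notin \Sigma$ \emph{admissible} if it lies over an odd rational prime which is
unramified in $E_\infty/\Q.$ All but finitely many primes of $k$ are admissible, and we fix one of
them. Its residue characteristic does not divide the order of any root of unity in $E_\infty.$ Hence
$\zeta \equiv 1$ implies $\zeta = 1$ for every root of unity $\zeta \in E_m.$ By Kronecker's theorem
it follows that
\begin{equation}
u \in \cO_{E_m}^\times, \quad u \equiv 1, \quad u^{1+c} = 1 \quad \Longrightarrow \quad u = 1.
\label{Kronecker}
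\end{equation}

Taking limits with respect to norms and corestrictions we define the compact
$\Z_l[[\mathcal{G}]]$-modules:
$$A := \varprojlim_m \, Cl^{\fq}(E_m) \otimes \Z_l, \quad\,\,
A' := \varprojlim_m \, Cl^{\fq}_{\Sigma}(E_m) \otimes \Z_l, \quad\,\,
Y := \varprojlim_m \, H^2_{\fq}(E_m,\Z_l(1)).$$
The natural map $A \rightarrow A'$ is surjective. By Lemma \ref{Kummer} and the choice of $E$ there is
the exact sequence
\begin{equation}
0 \rightarrow A' \rightarrow Y \rightarrow P, \qquad P := \bigoplus_{w \in \Sigma_f(E)} \Z_l,
\label{extension}
\end{equation}
where $\mathcal{G}$ acts on $P$ through $G_0.$ In particular:
\begin{equation}
(\gamma - 1)\, Y \subset A'.
\label{gamma Y}
\end{equation}

\subsection{The quotient by $1+c$}
The following proposition is a variant of Iwasawa's theorem that minus parts have no finite
submodules. The use of an auxiliary prime for this purpose is familiar from \cite{GP}. For $l = 2$ it
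is important that we take the quotient by $1+c.$

\begin{proposition}\label{torsion free}
Let $\overline{Y} := Y/(1+c)Y.$ The group $\overline{Y}^{\,\Gamma}$ is torsion free.
\end{proposition}
\begin{proof}
Let $\varepsilon$ be the quadratic character of $E/E^+.$ Consider the module
$M := \Z_l(1) \otimes \varepsilon$ over $E^+,$ and the module $I := \Z_l(1) \otimes \Z[G(E/E^+)].$
There are two exact sequences:
\begin{equation}
0 \rightarrow M \rightarrow I \rightarrow \Z_l(1) \rightarrow 0, \qquad\quad
0 \rightarrow \Z_l(1) \rightarrow I \rightarrow M \rightarrow 0.
\label{two sequences}
\end{equation}
By Shapiro's lemma $H^a_\fq(E_m^+, I) = H^a_\fq(E_m, \Z_l(1)).$ The map $I \rightarrow \Z_l(1)$
induces the corestriction from $E_m$ to $E_m^+,$ and the map $\Z_l(1) \rightarrow I$ induces the
restriction. Put
$$\mathcal{H}^a := \varprojlim_m \, H^a_{\fq}(E_m^+, M).$$

We first embed $\overline{Y}$ into $\mathcal{H}^2.$ Every complex conjugation acts by $-1$ on
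$\Z_l(1)$ and on $\varepsilon,$ so it acts trivially on $M.$ Since $H^3(\R,\Z_l) = 0,$ we get
$H^3_\fq(E_m^+,M) = 0$ by (\ref{H0H3}). The first sequence of (\ref{two sequences}) now shows that
$$\cores \, : \, H^2_\fq(E_m,\Z_l(1)) \rightarrow H^2_\fq(E_m^+,\Z_l(1))$$
is surjective. Because $\res \circ \cores = 1+c,$ this gives
\begin{equation}
\res \, H^2_\fq(E_m^+,\Z_l(1)) = (1+c)\, H^2_\fq(E_m,\Z_l(1)).
\label{res image}
\end{equation}
By the second sequence of (\ref{two sequences}) the following sequence is therefore exact:
$$H^2_\fq(E_m,\Z_l(1)) \stackrel{1+c}{\longrightarrow} H^2_\fq(E_m,\Z_l(1)) \longrightarrow
H^2_\fq(E_m^+,M).$$
Passing to the limit we obtain a $\Gamma$-equivariant monomorphism
$\overline{Y} \rightarrow \mathcal{H}^2.$ So it is enough to show that $(\mathcal{H}^2)^\Gamma$ is
torsion free.
\medskip

Let $U_m^- := \{u \in U(E_m) : u^{1+c} = 1\}.$ Since $H^0_\fq$ vanishes, the first sequence of
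(\ref{two sequences}) identifies $H^1_\fq(E_m^+,M)$ with the kernel of the corestriction on
$H^1_\fq(E_m,\Z_l(1)).$ By Lemma \ref{Kummer} and the flatness of $\Z_l$ this kernel is
$U_m^- \otimes \Z_l.$ By (\ref{Kronecker}) an element of $U_m^-$ is determined by its divisor. Hence
there is a $\Gamma$-equivariant monomorphism
\begin{equation}
H^1_\fq(E_m^+,M) \cong U_m^- \otimes \Z_l \, \longrightarrow \bigoplus_{w \in \Sigma_f(E_m)} \Z_l.
\label{divisor}
\end{equation}
The group $\Gamma$ fixes every prime of $\Sigma_f(E_m).$ So it acts trivially on $H^1_\fq(E_m^+,M)$
for all $m,$ and hence on $\mathcal{H}^1.$

By Shapiro's lemma $\mathcal{H}^a = H^a_\fq(E^+, M \otimes \Z_l[[\Gamma]]).$ The exact sequence
$$0 \rightarrow M \otimes \Z_l[[\Gamma]] \stackrel{\gamma-1}{\longrightarrow} M \otimes \Z_l[[\Gamma]]
\rightarrow M \rightarrow 0$$
and the equality $H^0_\fq(E^+,M) = 0$ give the exact sequence
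$$0 \rightarrow \mathcal{H}^1 \stackrel{\gamma-1}{\longrightarrow} \mathcal{H}^1 \rightarrow
H^1_\fq(E^+,M) \rightarrow (\mathcal{H}^2)^\Gamma \rightarrow 0.$$
Thus $\gamma - 1$ is both zero and injective on $\mathcal{H}^1,$ so $\mathcal{H}^1 = 0.$ Hence
$(\mathcal{H}^2)^\Gamma \cong H^1_\fq(E^+,M),$ and this group is torsion free by (\ref{divisor}).
\end{proof}

\section{Annihilators in the cyclotomic tower}

\subsection{Annihilators of class groups}
Put $\Theta_m := \Theta_{\Sigma}^{\fq}(E_m,0) \in \Z[G_m].$ Choose a set of representatives for
$G_0/\langle c \rangle$ in $G_0,$ and let $C_m \subset G_m$ be its inverse image. Then $G_m$ is the
disjoint union of $C_m$ and $c\,C_m.$ Let $\theta_m \in \Z[G_m]$ be the sum of those terms of
$\Theta_m$ which are indexed by $C_m.$ By (\ref{minus}):
$$\Theta_m = (1-c)\, \theta_m.$$
Both families are compatible with the projections $G_{m+1} \rightarrow G_m.$ They define elements
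$\Theta, \theta \in \Z_l[[\mathcal{G}]]$ such that $\Theta = (1-c)\,\theta.$

\begin{proposition}\label{class groups}
We have $\Theta A = 0,$ \, $\Theta A' = 0$ \, and \, $\theta A' \subset (1+c)\, Y.$
\end{proposition}
\begin{proof}
Represent a class in $Cl^\fq(E_m)$ by a prime $\fP$ as in Theorem \ref{BS}, and let $u$ be the
element given by that theorem. Since $u \equiv 1,$ the class is killed by $\Theta_m.$ This proves the
first two assertions.

Put $z := (1+u)/2.$ The prime $\fq$ does not divide $2,$ so $z \not= 0$ and $z \equiv 1.$ From
$u^c = u^{-1}$ we get $z^c = z/u,$ that is $z^{1-c} = u.$ Hence the ideal
$\mathfrak{b} := \fP^{\theta_m} (z)^{-1}$ satisfies
$$\mathfrak{b}^{1-c} = \fP^{\Theta_m}(u)^{-1} = (1).$$
So $\mathfrak{b}$ is fixed by $c.$ It is prime to $\fq$ and has the same class as $\fP^{\theta_m}.$
The extension $E_m/E_m^+$ is unramified outside $\Sigma.$ Therefore $\mathfrak{b}$ is the product of
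an ideal supported on $\Sigma_f(E_m)$ and of an ideal extended from $E_m^+.$ This shows that
$\theta_m \, Cl^\fq_\Sigma(E_m)$ lies in the image of $Cl^\fq_\Sigma(E_m^+).$ By Lemma \ref{Kummer}
and (\ref{res image}):
$$\theta_m \, (Cl^\fq_\Sigma(E_m) \otimes \Z_l) \, \subset \, (1+c)\, H^2_\fq(E_m,\Z_l(1)).$$
By compactness the inverse limit of the groups on the right is $(1+c)Y.$
\end{proof}

The next lemma is Chevalley's argument on ambiguous ideal classes. Its use on the minus part of a
cyclotomic tower goes back to Greenberg \cite{Gr}.

\begin{lemma}\label{ambiguous}
Let $h := |Cl^\fq(E)|.$ The image of $A^\Gamma$ in $A'$ is annihilated by $h\,(1-c).$
\end{lemma}
\begin{proof}
It is enough to prove this for the image of $Cl^\fq(E_m)^\Gamma$ in $Cl^\fq_\Sigma(E_m),$ for each
$m.$ Let $\fa$ be an ideal of $E_m$ prime to $\fq$ such that $\fa^{\gamma-1} = (\alpha)$ with
$\alpha \equiv 1.$ The norm $\eta := N_{E_m/E}(\alpha)$ is a unit and $\eta \equiv 1.$ By
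(\ref{Kronecker}) we have $\eta^{1-c} = 1.$ Hilbert's Theorem 90 gives $\beta \in E_m^\times$ such that
$$\alpha^{1-c} = \beta^{\gamma-1}.$$

We may multiply $\beta$ by any element of $E^\times.$ The part of the divisor of $\beta$ over $\fq$
is fixed by $\Gamma,$ and $\fq$ is unramified in $E_m.$ So we can arrange that $\beta$ is a unit at
all primes over $\fq.$ Since $\beta^{\gamma-1} \equiv 1,$ the residue of $\beta$ then lies in
$$((\cO_{E_m}/\fq\cO_{E_m})^\times)^\Gamma = (\cO_E/\fq\cO_E)^\times.$$
Hence we can arrange that $\beta \equiv 1.$

The ideal $\fa^{1-c}(\beta)^{-1}$ is prime to $\fq,$ has the same class as $\fa^{1-c},$ and is fixed
by $\Gamma.$ The extension $E_m/E$ is unramified outside $\Sigma.$ So the class of this ideal in
$Cl^\fq_\Sigma(E_m)$ comes from $Cl^\fq(E),$ and it is killed by $h.$
\end{proof}

\subsection{Annihilators of the second cohomology}

\begin{proposition}\label{bounded}
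Let $g := |G_0|.$ Then $2gh \, \Theta\, Y = 0.$
\end{proposition}
\begin{proof}
Let $e_0$ be the sum of the idempotents of those complex characters $\chi$ of $G_0$ for which
$\chi(\Theta_0) = 0.$ This set of characters is stable under Galois conjugation, because
$\Theta_0 \in \Z[G_0].$ Hence $g e_0 \in \Z[G_0],$ and $e_0 \Theta_0 = 0.$ Choose a lift
$e \in \Z_l[[\mathcal{G}]]$ of $g e_0.$

A character which occurs in the permutation representation of $G_0$ on $\Sigma_f(E)$ is trivial on
the decomposition group of some finite prime of $\Sigma.$ By (\ref{finite zero}) it vanishes on
$\Theta_0.$ Hence $e$ acts on $P$ as multiplication by $g,$ and (\ref{extension}) gives
\begin{equation}
(g - e)\, Y \subset A'.
\label{g minus e}
\end{equation}

The kernel of $\Z_l[[\mathcal{G}]] \rightarrow \Z_l[G_0]$ is generated by $\gamma - 1,$ and it
contains $e\Theta.$ So we can write
$$e\,\Theta = (\gamma - 1)\, \Theta', \qquad \Theta' \in \Z_l[[\mathcal{G}]].$$
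Since $\Theta A = 0,$ we have $\Theta' A \subset A^\Gamma.$ The map $A \rightarrow A'$ is surjective,
so Lemma \ref{ambiguous} gives
\begin{equation}
h\,(1-c)\,\Theta' A' = 0.
\label{derivative}
\end{equation}

Let $y \in Y.$ By (\ref{g minus e}) and the equality $\Theta A' = 0$ we get
$$g\,\Theta y = \Theta\,(g-e)\,y + \Theta'(\gamma-1)\,y = \Theta'(\gamma-1)\,y.$$
By (\ref{gamma Y}) and (\ref{derivative}) this element is killed by $h\,(1-c).$ The claim follows
because $(1-c)\,\Theta = 2\Theta.$
\end{proof}

\begin{theorem}\label{Iwasawa}
We have $\theta\, Y \subset (1+c)\,Y$ and $\Theta\, Y = 0.$
\end{theorem}
\begin{proof}
By (\ref{gamma Y}) and Proposition \ref{class groups}:
$$(\gamma - 1)\,\theta\, Y \subset \theta A' \subset (1+c)\,Y.$$
Hence $\theta\, \overline{Y} \subset \overline{Y}^{\,\Gamma}.$ The element $c$ acts on $\overline{Y}$
by $-1,$ so $\Theta$ acts on it as $2\theta.$ By Proposition \ref{bounded} the group
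$\theta\,\overline{Y}$ is killed by $4gh.$ It is therefore zero by Proposition \ref{torsion free}.
This is the first assertion. The second follows from it because $(1-c)(1+c) = 0.$
\end{proof}

\noindent
This proves Theorem \ref{Theorem 1.1}.

\begin{corollary}\label{finite level}
Let $m \geq 0$ and $r \geq 1,$ and put $B := H^2(\cO_{E_m,\Sigma}, \, \mu_{l^r}).$ Then
$$\theta_m B \subset (1+c)\,B \qquad \text{and} \qquad \Theta_m B = 0.$$
\end{corollary}
\begin{proof}
The fields $E_m$ are totally imaginary. By Lemma \ref{right exact}, compactness and (\ref{relative}),
each of the equivariant maps
$$Y \rightarrow H^2_\fq(E_m,\Z_l(1)) \rightarrow H^2_\fq(E_m,\mu_{l^r}) \rightarrow B$$
is surjective. Now apply Theorem \ref{Iwasawa}.
\end{proof}

\section{Annihilators of even K-groups}

\subsection{CM fields and totally real fields}\label{descent}

\begin{proposition}\label{twist}
Let $\fq$ be admissible. For all $n \geq 1$ and $r \geq 1$ the element $\Theta_\Sigma^\fq(F,-n)$
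annihilates the group $H := H^2(\cO_{F,\Sigma}, \, \mu_{l^r}^{\otimes (n+1)}).$
\end{proposition}
\begin{proof}
Choose $m$ such that $\mu_{l^r} \subset E_m,$ and let $\zeta$ be a generator of
$\mu_{l^r}^{\otimes n}.$ The cup product with $\zeta$ is an isomorphism of the group $B$ of
Corollary \ref{finite level} onto
$$B_n := H^2(\cO_{E_m,\Sigma}, \, \mu_{l^r}^{\otimes (n+1)}).$$
For $\sigma \in G_m$ and $x \in B$ we have
$\sigma(x \cup \zeta) = \omega(\sigma)^n (\sigma x) \cup \zeta.$ Hence
$(\xi x) \cup \zeta = t_n(\xi)(x \cup \zeta)$ for all $\xi \in \Z/l^r[G_m].$ Since
$t_n(c) = (-1)^n c,$ Corollary \ref{finite level} gives:
\begin{equation}
t_n(\theta_m)\, B_n \subset (1 + (-1)^n c)\, B_n, \qquad\quad t_n(\Theta_m)\, B_n = 0.
\label{twisted}
\end{equation}
The map $\cores : B_n \rightarrow H$ is equivariant with respect to the projection
$G_m \rightarrow G.$ By Theorem \ref{DR} this projection takes $t_n(\Theta_m)$ to
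$\Theta_\Sigma^\fq(F,-n)$ modulo $l^r.$
\medskip

If $F$ is a CM field or $l$ is odd, then $\cores$ is surjective by Lemma \ref{right exact}. In this
case the claim follows from the second part of (\ref{twisted}).
\medskip

Now let $F$ be totally real and let $l = 2.$ Then $c$ maps to $1$ in $G.$ Let
$\vartheta \in \Z/2^r[G]$ be the image of $t_n(\theta_m).$ From $\Theta_m = (1-c)\,\theta_m$ we get
$$\Theta_\Sigma^\fq(F,-n) = (1 - (-1)^n)\, \vartheta \quad \text{in} \quad \Z/2^r[G].$$
For $n$ even this element is zero. For $n$ odd it equals $2\vartheta,$ and the first part of
(\ref{twisted}) gives
$$\vartheta \cdot \cores(B_n) \subset \cores((1-c)\,B_n) = 0.$$
So it remains to show that $2H \subset \cores(B_n).$ The field $F' := F(\mu_4)$ is a totally
imaginary quadratic extension of $F$ contained in $E_m.$ For $x \in H$ we have
$2x = \cores_{F'/F} \res_{F'/F}(x).$ The corestriction from $E_m$ to $F'$ is surjective by
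Lemma \ref{right exact}. Hence $2x \in \cores(B_n).$
\end{proof}

\begin{theorem}\label{etale CS}
For every $n \geq 1$ the ideal $\mathcal{I}_S(F,n)$ annihilates $H^2(\cO_{F,\Sigma}, \, \Z_l(n+1)).$
\end{theorem}
\begin{proof}
Let $\fq$ be admissible. Passing to the limit over $r$ in Proposition \ref{twist}, we see that
$\Theta_\Sigma^\fq(F,-n)$ annihilates this group. We have
$$\Theta_\Sigma^\fq(F,-n) = (1 - N\fq^{n+1}\sigma_\fq^{-1})\, \Theta_S(F,-n)
\prod_{v \in \Sigma \setminus S} (1 - Nv^{n}\sigma_v^{-1}).$$
Every $v \in \Sigma \setminus S$ divides $l,$ and $n \geq 1.$ So each factor of the last product is a
unit of $\Z_l[G].$ Hence $(1 - N\fq^{n+1}\sigma_\fq^{-1})\,\Theta_S(F,-n)$ annihilates the group. This
holds for all but finitely many primes $\fq,$ so the theorem follows by Lemma \ref{generators}.
\end{proof}

\noindent
Since $\cO_{F,\Sigma} = \cO_{F,S}[1/l],$ this is Theorem \ref{Theorem 1.2}.

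\begin{theorem}\label{CS}
For every $n \geq 1$ the ideal $\mathcal{I}_S(F,n)$ annihilates $K_{2n}(\cO_{F,S})$ and
$K_{2n}(\cO_F).$
\end{theorem}
\begin{proof}
If $F$ is totally real and $n$ is even, then $\Theta_S(F,-n) = 0$ by (\ref{infinite zero}), and there
is nothing to prove. Otherwise $F$ is totally imaginary or $n$ is odd. By (\ref{inclusions}) and
Theorem \ref{QL} there is then, for every prime $l,$ an equivariant monomorphism
$$K_{2n}(\cO_{F,S}) \otimes \Z_l \, \longrightarrow \, H^2(\cO_{F,S}[1/l], \, \Z_l(n+1)).$$
By Theorem \ref{etale CS} the ideal $\mathcal{I}_S(F,n)$ annihilates every primary component of the
finite group $K_{2n}(\cO_{F,S}).$ This group contains $K_{2n}(\cO_F).$
\end{proof}

\noindent
This proves Theorem \ref{Theorem 1.3}.

\begin{example}
Let $F = k = \Q,$ $S = \{\infty\}$ and $n = 1.$ Then $|W^2(\Q)| = 24$ and $\zeta_\Q(-1) = -1/12,$ so
$\mathcal{I}_S(\Q,1) = 2\Z.$ Since $K_2(\Z) = \Z/2,$ one cannot in general divide the ideal in
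Theorem \ref{CS} by $2.$
\end{example}

\subsection{Arbitrary abelian extensions}
In this section $F/k$ is any finite abelian extension.

\begin{proof}[Proof of Theorem \ref{Theorem 1.4}]
Let $N \subset G$ be the subgroup generated by the products $c_v c_{v'},$ where $v$ and $v'$ run over
the real places of $k.$ It is generated by $[k:\Q]-1$ elements of order at most $2.$ An intermediate
field is a CM field or is totally real exactly when all the $c_v$ have the same restriction to it.
Hence $F_0 = F^N,$ and $[F:F_0] = |N|$ divides $2^{[k:\Q]-1}.$

If a character $\chi$ of $G$ is nontrivial on $N,$ then both signs occur among the values
$\chi(c_v).$ By (\ref{infinite zero}) such a character vanishes on $\Theta_S(F,-n).$ Put
$\nu := \sum_{\sigma \in N} \sigma.$ It follows that
$$|N| \, \xi = \nu\, \xi \qquad \text{for every} \quad \xi \in \mathcal{I}_S(F,n).$$
Since $W^{n+1}(F_0) \subset W^{n+1}(F),$ the image $\xi_0$ of $\xi$ in $\Z[G/N]$ belongs to
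$\mathcal{I}_S(F_0,n).$ The extension $\cO_{F,S}/\cO_{F_0,S}$ is finite \'etale with Galois group $N.$
So $\nu$ acts on $K_{2n}(\cO_{F,S})$ as $\res \circ \, Tr,$ where $Tr$ is the transfer to
$K_{2n}(\cO_{F_0,S}).$ For $x \in K_{2n}(\cO_{F,S})$ Theorem \ref{CS}, applied to $F_0,$ gives
$$|N|\,\xi x = \res (Tr(\xi x)) = \res(\xi_0 \, Tr(x)) = 0. \qedhere$$
\end{proof}

\section{Stickelberger splitting of the boundary map}

By results of Quillen and Soul\'e \cite[Chap. V, Theorem 6.8]{We}, for every $n \geq 1$ there is the
exact sequence of $G$-modules
\begin{equation}
0 \rightarrow K_{2n}(\cO_F) \rightarrow K_{2n}(F) \stackrel{\partial}{\longrightarrow}
\bigoplus_v K_{2n-1}(\kappa_v) \rightarrow 0,
\label{localization}
\end{equation}
where $v$ runs over the finite primes of $F.$

\begin{proof}[Proof of Corollary \ref{Corollary 1.5}]
The group $G$ is abelian, so multiplication by $\xi$ is an equivariant endomorphism of $K_{2n}(F).$
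By Theorem \ref{CS} it vanishes on $K_{2n}(\cO_F).$ By (\ref{localization}) it factors uniquely as
$\lambda_\xi \circ \partial,$ and $\lambda_\xi$ is equivariant. Moreover
$$\partial \circ \lambda_\xi \circ \partial = \partial \circ \xi = \xi \circ \partial.$$
Since $\partial$ is surjective, this gives $\partial \circ \lambda_\xi = \xi.$
\end{proof}

\begin{corollary}
Let $F$ be a CM field or a totally real field and let $n \geq 1.$ The ideal $\mathcal{I}_S(F,n)$
annihilates the group $\bigcap_{N \geq 1} N K_{2n}(F)$ of divisible elements.
\end{corollary}
\begin{proof}
The last term of (\ref{localization}) is a direct sum of finite groups, so it has no nonzero divisible
element. Hence the divisible elements of $K_{2n}(F)$ lie in $K_{2n}(\cO_F),$ and Theorem \ref{CS}
applies.
\end{proof}

\end{document}
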